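\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Pros}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\allowdisplaybreaks \numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ri}{\mathcal{R}_{1}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\centerline{\Large\bf Sharp well-posedness and non-uniqueness for the 2D}
\smallskip
\centerline{\Large\bf Euler-Boussinesq-B\'enard equations with critical dissipation}
\bigskip\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract:}~~We study the two-dimensional Euler-Boussinesq-B\'enard equations with critical thermal dissipation when the initial temperature $\theta_0$ is only square integrable. A global solution exists for all data in the scaling-critical space $H^1\times L^2$. For bounded initial vorticity, a solution with bounded vorticity exists if and only if the Riesz transform $\Ri\theta_0$ is bounded. This solution is global and is unique among all solutions with $H^1$ velocity. This removes the exponential integrability assumption from a theorem of Ye (arXiv:2306.10670). The remaining assumption cannot be dropped, even for uniqueness: we construct an initial temperature lying in every $L^p$, $1<p<\infty$, for which the unforced equations have a continuum of solutions starting from rest.

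\vskip 1mm
{\bf AMS Subject Classification 2020:}\quad 35Q35; 35A02; 35R11; 76B03.

{\bf Keywords:} B\'enard equations; Critical dissipation; Yudovich's type data; Uniqueness; Non-uniqueness.

\section{Introduction and main results}

We consider the two-dimensional (2D) Euler-Boussinesq-B\'enard equations with critical dissipation
\begin{equation}\label{BE}
\left\{\aligned
&\partial_{t}u+(u\cdot\nabla)u+\nabla p=\theta e_{2},\qquad x\in\R^{2},\ t>0,\\
&\partial_{t}\theta+(u\cdot\nabla)\theta+\Lambda\theta=\gamma u_{2},\\
&\nabla\cdot u=0,\\
&u|_{t=0}=u_{0},\quad \theta|_{t=0}=\theta_{0}.
\endaligned\right.
\end{equation}
The unknowns are the velocity $u=(u_1,u_2)$, the pressure $p$ and the temperature $\theta$. Here $e_2=(0,1)$, $\gamma\in\R$ and $\Lambda\triangleq(-\Delta)^{1/2}$. The system models convection in an inviscid fluid, and the term $\gamma u_2$ comes from the transport of a linear background temperature. We write $\omega\triangleq\partial_1u_2-\partial_2u_1$ for the vorticity and $\Ri\triangleq\Lambda^{-1}\partial_1$.

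For $\gamma=0$ one recovers the Euler-Boussinesq equations. Their global well-posedness is due to Chae \cite{Chae} when $\Lambda$ is replaced by $-\Delta$, and to Hmidi and Zerguine \cite{HZ} for $\Lambda^\beta$ with $1<\beta<2$. Hmidi, Keraani and Rousset \cite{HKR} reached the critical case by means of the unknown $\Gamma\triangleq\omega+\Ri\theta$, and Xu and Xue \cite{XX} obtained Yudovich type solutions in that case. For recent progress on smooth solutions in the presence of fractional viscosity, see \cite{LWXY}.

For $\gamma\neq0$ the maximum principle for $\theta$ is lost. Yudovich's theorem \cite{Yu} was extended to this setting by Danchin and Paicu \cite{DP} for the Laplacian, and by Wu and Xue \cite{WX} for $1<\beta<2$. The critical system \eqref{BE} was solved by Ye \cite{Ye}, whose theorem is, to our knowledge, the best one available. It gives a unique global solution with bounded vorticity when $u_0\in L^2$, $\omega_0\in L^2\cap L^\infty$ and
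\begin{equation}\label{old}
\Ri\theta_0\in L^\infty,\qquad \theta_0\in\mathbb{L}\triangleq\Big\{g:\ \sup_{m\ge2}\frac{\|g\|_{L^m}}{m}<\infty\Big\}.
\end{equation}

The energy estimate requires only $\theta_0\in L^2$, and we ask which of the conditions in \eqref{old} are really needed. The difficulty is one of scaling. For $\gamma=0$ the symmetry $(u,\theta)\mapsto(u,\lambda\theta)(\lambda t,\lambda x)$ preserves $\|\omega\|_{L^2}$ and $\|\theta\|_{L^2}$. The vorticity estimate of \cite{Ye} needs $\theta\in L^1_tL^\infty$, and for $L^2$ data this fails even for the linear flow $e^{-t\Lambda}$.

By an \emph{$H^1$ solution} on $[0,T]$ we mean a distributional solution of \eqref{BE} with
$$u\in L^\infty(0,T;H^1),\qquad \theta\in L^\infty(0,T;L^2)\cap L^2(0,T;H^{\frac12}).$$
It is called global if this holds for all $T$. Our first result reads as follows.

\begin{thm}\label{Th1}
Let $\gamma\in\R$, let $u_0\in H^1(\R^2)$ be divergence-free and let $\theta_0\in L^2(\R^2)$.
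\begin{enumerate}
\item[(i)] The system \eqref{BE} has a global $H^1$ solution.
\item[(ii)] If $\omega_0\in L^\infty$ and $\Ri\theta_0\in L^\infty$, then the $H^1$ solution is unique, and
$$u\in C([0,\infty);H^1),\qquad \omega,\ \Ri\theta\in L^\infty_{loc}([0,\infty);L^\infty),$$
$$\theta\in C([0,\infty);L^2)\cap L^1_{loc}([0,\infty);C^{\frac15}).$$
\item[(iii)] Conversely, if some $H^1$ solution satisfies $\omega\in L^\infty((0,T)\times\R^2)$ for some $T>0$, then $\omega_0\in L^\infty$ and $\Ri\theta_0\in L^\infty$.
\end{enumerate}
\end{thm}

One may still hope that the solution in (i) is unique whenever $\omega_0$ is bounded, at least for temperatures of high integrability. Our second result disproves this.

\begin{thm}\label{Th2}
Let $\gamma\in\R$. There exists $\theta_0\in\bigcap_{1<p<\infty}L^p(\R^2)$ such that \eqref{BE} with $u_0=0$ has a continuum of distinct global $H^1$ solutions. Each of them satisfies
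$$\omega,\ \theta\in L^\infty_{loc}([0,\infty);L^p)\qquad\text{for all }2\le p<\infty.$$
\end{thm}

\begin{rem}
Part (ii) allows temperatures which lie in no $L^p$ with $p>2$. Indeed, let $\theta_0=g(x_1)h(x_2)$ with $g$ a Schwartz function and $h\in L^2(\R)$ arbitrary. The Cauchy-Schwarz inequality in $\xi_2$ gives $\|\Ri\theta_0\|_{L^\infty}\le C\|h\|_{L^2}\int|\xi_1|^{1/2}|\widehat g(\xi_1)|\,d\xi_1$. On the other hand, by (iii) no $H^1$ solution has bounded vorticity when $\theta_0$ is the indicator function of a disc.
\end{rem}

\begin{rem}
For Theorem \ref{Th1} we use the unknown $\Gamma$ of \cite{HKR}. From \cite{Ye} we take a commutator estimate, the global existence of smooth solutions, and the idea of bounding $\|\theta\|_{L^\infty}$ by a logarithm. The new work is near $t=0$. For (i) we measure $\omega(t)$ in a time-dependent norm of $L^{4/3}+L^4$. For (ii) and (iii) we observe that $\theta_0\in L^2$ and $\Ri\theta_0\in L^\infty$ together imply the subcritical bound $\theta_0\in B^{-2/3}_{\infty,\infty}$.
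\end{rem}

\begin{rem}
Non-uniqueness for the 2D Euler equations with $L^p$ vorticity was proved with a force by Vishik \cite{Vi}, and recently without a force by Choi \cite{Ch}, Coiculescu \cite{Co}, and Hou, Qin, Song and Zhang \cite{HQSZ}. As in \cite{HQSZ}, and in the spirit of Lorenz \cite{Lo}, we carry a perturbation from the finest scale to a fixed scale and conclude by compactness. These Euler theorems do not apply to \eqref{BE}, where the temperature adds to the velocity a log-Lipschitz field that depends on the solution. We use a chain of almost resonant unstable vortices and a winding number argument, which tolerate such a field and need no reference solution. The vortex is of the shielded type studied in \cite{Fl,CFMS}.
\end{rem}

\begin{rem}
The temperature constructed for Theorem \ref{Th2} does not belong to $\mathbb{L}$. We do not know whether uniqueness can fail for $\omega_0\in L^2\cap L^\infty$ and $\theta_0\in\mathbb{L}$, or $\theta_0\in L^2\cap L^\infty$, when $\Ri\theta_0$ is unbounded.
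\end{rem}

Section \ref{s2} collects commutator estimates and linear estimates. Theorem \ref{Th1} is proved in Section \ref{s3} and Theorem \ref{Th2} in Section \ref{s4}.

\section{Preliminaries}\label{s2}

We write $\|\cdot\|_p$ for the norm of $L^p(\R^2)$, $C^a$ for the inhomogeneous H\"older spaces, and $\Delta_j$, $S_j$ for the inhomogeneous Littlewood-Paley operators (see \cite{BCD}). The Biot-Savart kernel is $\K(x)=x^\perp/(2\pi|x|^2)$. We also use the increasing function $\mm(\rho)\triangleq\rho\ln(e+1/\rho)$.

We rely on three known facts.

(F1) Divergence-free data in $H^\infty=\bigcap_sH^s$ generate a unique global solution of \eqref{BE}, continuous in time with values in every $H^s$ (\cite[Theorem A.1 and Remark 1.1]{Ye}). We call these solutions smooth.

(F2) Let $u\in L^\infty(0,T;H^1)$ be divergence-free and $F\in L^1(0,T;L^2)$. Given an $L^2$ datum at any time in $[0,T]$, the equation $\partial_tg+u\cdot\nabla g=F$ has exactly one solution in $L^\infty(0,T;L^2)$. It belongs to $C([0,T];L^2)$ and obeys the usual $L^p$ bounds for $2\le p\le\infty$ (\cite{DL}).

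(F3) For $t>0$ let $\mathcal N_t(g)\triangleq\inf\{t^{-1}\|g'\|_{4/3}+\|g''\|_4:\ g=g'+g''\}$. Since $(L^{4/3},L^4)_{1/2,2}=L^2$ (\cite[Theorem 5.2.1]{BL}), we have
\begin{equation}\label{real}
\int_0^\infty\mathcal N_t(g)^2\,dt\le C\|g\|_2^2.
\end{equation}

\begin{lemma}\label{Lcom}
Let $u$ be divergence-free, $1<p<\infty$ and $j\ge0$, and let $T_j$ be $\Delta_j$ or $\Delta_j\Ri$. Then
\begin{align}
\|[\Ri,u\cdot\nabla]\theta\|_p&\le C_p\|\nabla u\|_p\|\theta\|_\infty,\label{c1}\\
\|[\Ri,u\cdot\nabla]\theta\|_2&\le C\min\{\|\nabla u\|_4\|\theta\|_4,\ \|u\|_4\|\nabla\theta\|_4\},\label{c2}\\
\|[\Ri,u\cdot\nabla]\theta\|_\infty&\le C\|u\|_{C^{7/8}}\|\theta\|_{C^{1/5}},\label{c3}\\
\|[T_j,u\cdot\nabla]\theta\|_\infty&\le C2^{j/8}\|u\|_{C^{7/8}}\min\{\|\theta\|_\infty,\ 2^j\|\theta\|_2\}.\label{c4}
\end{align}
\end{lemma}

\begin{proof}
Estimate \eqref{c1} is \cite[Lemma 2.2]{Ye}. The first bound in \eqref{c2} is Calder\'on's commutator theorem \cite{Ca}, and the second is H\"older's inequality. If $k$ is the kernel of $\Ri$, an integration by parts gives
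$$[\Ri,u\cdot\nabla]\theta(x)=\int\nabla k(x-y)\cdot\big(u(y)-u(x)\big)\big(\theta(y)-\theta(x)\big)\,dy.$$
Since $|\nabla k(y)|\le C|y|^{-3}$ and $\frac78+\frac15>1$, we get \eqref{c3}. The kernel of $T_j$ is $k_j=2^{2j}k_0(2^j\cdot)$ with $k_0$ a Schwartz function, and
$[T_j,u\cdot\nabla]\theta(x)=\int\nabla k_j(x-y)\cdot(u(y)-u(x))\theta(y)\,dy$. This yields \eqref{c4}.
\end{proof}

The symbol of $\Ri$ vanishes on a line. The next inequality shows that $\Ri\theta$ still gives some control of $\theta$.

\begin{lemma}\label{Lan}
For $j\ge0$ it holds that $\|\Delta_j\theta\|_\infty^3\le C2^{2j}\|\theta\|_2^2\,\|\Delta_j\Ri\theta\|_\infty$.
\end{lemma}

\begin{proof}
Let $g=\Delta_j\theta$. Integrating first in $x_1$ and then in $x_2$, we find
$$|g(x)|^3\le3\|\partial_1g\|_\infty\int_\R g(\tau,x_2)^2\,d\tau\le6\|\partial_1g\|_\infty\|g\|_2\|\partial_2g\|_2.$$
As $\partial_1g=\Lambda\Delta_j\Ri\theta$, the claim follows from Bernstein's inequality.
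\end{proof}

We turn to the linear equation
\begin{equation}\label{lin}
\partial_t\theta+u\cdot\nabla\theta+\Lambda\theta=F,\qquad\theta|_{t=0}=\theta_0\in L^2.
\end{equation}

\begin{lemma}\label{Llin}
Let $u\in L^\infty(0,T;H^1)$ be divergence-free and $F\in L^2(0,T;L^2+L^{4/3})$. Every solution $\theta\in L^\infty_tL^2\cap L^2_tH^{1/2}$ of \eqref{lin} satisfies the energy identity. In particular it is unique and belongs to $C([0,T];L^2)$. If $F\in L^\infty_t(L^2\cap L^4)$, then
\begin{equation}\label{nash}
\|\theta(t)\|_\infty\le\frac Ct\|\theta_0\|_2+C\int_0^t\min\Big\{\frac{\|F(\tau)\|_2}{t-\tau},\ \frac{\|F(\tau)\|_4}{\sqrt{t-\tau}}\Big\}\,d\tau,
\end{equation}
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Mollify \eqref{lin} in $x$. Since $\nabla u\in L^\infty_tL^2$ and $\theta\in L^2_tL^4$, the commutator of the mollifier with $u\cdot\nabla$, applied to $\theta$, tends to zero in $L^2_tL^{4/3}$ by \cite[Lemma II.1]{DL}. This gives the energy identity. Uniqueness and the identity then show that the solutions with mollified $(u,F,\theta_0)$ converge to $\theta$ in $L^2_tH^{1/2}$. So it suffices to prove \eqref{nash} for smooth coefficients.

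The propagator $\mathcal S(t,\tau)$ of \eqref{lin} is a contraction on every $L^p$. The energy identity and Nash's inequality $\|g\|_2^3\le C\|g\|_1\|\Lambda^{1/2}g\|_2^2$ give $\|\mathcal S(t,\tau)\|_{L^1\to L^2}\le C/(t-\tau)$. The adjoint equation has the same form. By duality and interpolation, $\|\mathcal S(t,\tau)\|_{L^p\to L^\infty}\le C(t-\tau)^{-2/p}$ for $p\ge2$, and Duhamel's formula gives \eqref{nash}.
\end{proof}

\begin{lemma}\label{Lsm}
There is an absolute constant $\varepsilon_0>0$ such that every $H^1$ solution on $[0,T]$ has the following properties, with $C=C(\gamma)$.

{\rm(a)} If at each time $\omega=\omega'+\omega''$ with $\|\omega'\|_2\le\varepsilon_0$ and $\|\omega''\|_4\le N$, then
\begin{equation}\label{wt}
\int_0^Tt^2\|\nabla\theta\|_4^2\,dt\le C(1+T^2N^4)\int_0^T\|\Lambda^{\frac12}\theta\|_2^2\,dt+CT^3\|u\|_{L^\infty_TH^1}^2.
\end{equation}

{\rm(b)} If $U\triangleq1+\|u\|_{L^\infty_TC^{7/8}}<\infty$ and $\|\Delta_j\theta_0\|_\infty\le B2^{3j/4}$ for all $j\ge0$, then
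\begin{align}
\|\theta\|_{L^1_TL^\infty}&\le CB+CT\big(1+\|\theta\|_{L^\infty_TL^2}\big)U^2,\label{sm1}\\
\|\Delta_j\theta\|_{L^1_TL^\infty}&\le C2^{-j/4}B+C2^{-7j/8}U\big(\|\theta\|_{L^1_TL^\infty}+T\big),\qquad j\ge0.\label{sm2}
\end{align}
\end{lemma}

\begin{proof}
Only \eqref{lin} with $F=\gamma u_2$ is used, and the hypotheses are preserved by mollification. As in the previous proof, we may assume that $u$ and $\theta_0$ are smooth in $x$.

(a) Put $D=\|\Lambda^{3/2}\theta\|_2$. Testing with $-\Delta\theta$ gives
$$\frac12\frac d{dt}\|\nabla\theta\|_2^2+D^2\le C\varepsilon_0\|\nabla\theta\|_4^2+CN\|\nabla\theta\|_{8/3}^2+|\gamma|\,\|u\|_{H^1}D.$$
We have $\|\nabla\theta\|_4\le CD$ and $\|\nabla\theta\|_{8/3}^2\le C\|\Lambda^{1/2}\theta\|_2^{1/2}D^{3/2}$. For small $\varepsilon_0$ it follows that
$$\frac d{dt}\|\nabla\theta\|_2^2+D^2\le CN^4\|\Lambda^{\frac12}\theta\|_2^2+C\|u\|_{H^1}^2.$$
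Multiply by $t^2$, integrate, and use $2t\|\nabla\theta\|_2^2\le\frac12t^2D^2+2\|\Lambda^{1/2}\theta\|_2^2$.

(b) Let $g=\pm\Delta_j\theta$ with $g(x_0)=\|g\|_\infty$. Then $\Lambda g(x_0)\ge c2^j\|g\|_\infty$, which is the frequency localized maximum principle of \cite{WZ}. Indeed, if $\rho$ is a Schwartz function with integral one and spectrum in $\{|\xi|<\frac12\}$, then $|2^{2j}\rho(2^jy)|\le C2^{-j}|y|^{-3}$, and so
$$g(x_0)=\int\big(g(x_0)-g(x_0-y)\big)2^{2j}\rho(2^jy)\,dy\le C2^{-j}\Lambda g(x_0).$$
Together with \eqref{c4}, this gives for almost every $t$
$$\frac d{dt}\|\Delta_j\theta\|_\infty+c2^j\|\Delta_j\theta\|_\infty\le C2^{j/8}U\|\theta\|_\infty+CU.$$
Integration yields \eqref{sm2}. Now sum \eqref{sm2} over $j\ge J$, where $2^{7J/8}$ is comparable to a large fixed multiple of $U$, and use $\|S_J\theta\|_\infty\le C2^J\|\theta\|_2$. The term containing $\|\theta\|_{L^1_TL^\infty}$ is absorbed by the left side, and \eqref{sm1} follows.
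\end{proof}

\section{The proof of Theorem \ref{Th1}}\label{s3}

We first derive \emph{a priori} estimates, and then prove existence, uniqueness and the converse (iii). As in \cite{HKR,Ye}, we use the equations
\begin{equation}\label{Gam}
(\partial_t+u\cdot\nabla)\Gamma=f,\qquad(\partial_t+u\cdot\nabla+\Lambda)\Ri\theta=f,\qquad f\triangleq\gamma\Ri u_2-[\Ri,u\cdot\nabla]\theta.
\end{equation}

\subsection{\emph{A priori} estimates}
Let $\mathcal D$ be a set of $H^\infty$ data which is relatively compact in $H^1\times L^2$, and consider the corresponding smooth solutions on $[0,T]$. In this subsection constants depend only on $\mathcal D$, $\gamma$ and $T$. The energy estimate gives
\begin{equation}\label{en}
\|u(t)\|_2^2+\|\theta(t)\|_2^2+\int_0^t\|\Lambda^{\frac12}\theta\|_2^2\,d\tau\le C.
\end{equation}
Let $\mathcal T(t,\tau)$ be the propagator of $\partial_t+u\cdot\nabla$. Like $\mathcal S(t,\tau)$, it is a contraction on every $L^p$. By \eqref{Gam},
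\begin{equation}\label{duh}
\omega(t)=\mathcal T(t,0)\Gamma_0-\mathcal S(t,0)\Ri\theta_0+\int_0^t\big(\mathcal T(t,\tau)-\mathcal S(t,\tau)\big)f(\tau)\,d\tau.
\end{equation}

\begin{Pros}\label{P1}
For all data in $\mathcal D$ and $0<t\le T$, we have $\|u(t)\|_{H^1}+t\|\theta(t)\|_\infty\le C$.
\end{Pros}

\begin{proof}
\emph{Step 1: the dissipation is small for short times.} By \eqref{en} and the equation, $\|\theta(t)-\theta_0\|_{H^{-3}}\le Ct$. Hence, for every $J\ge0$,
\begin{align*}
2\int_0^t\|\Lambda^{\frac12}\theta\|_2^2\,d\tau&\le\|\theta_0\|_2^2-\|\theta(t)\|_2^2+Ct\le2\langle\theta_0-\theta(t),\theta_0\rangle+Ct\\
&\le C\|\theta_0-S_J\theta_0\|_2+C2^{3J}t.
\end{align*}
By compactness, the left side tends to zero as $t\to0$, uniformly on $\mathcal D$.

\emph{Step 2: short times.} Set $Y(t)=\int_0^t\|f\|_2\,d\tau$ and $G(t)=t\|\nabla\theta(t)\|_4+\|\theta(t)\|_4$. For any splitting $\omega=\omega'+\omega''$, the field $u'=\K*\omega'$ satisfies $\|u'\|_4\le C\|\omega'\|_{4/3}$ and $\|\nabla(u-u')\|_4\le C\|\omega''\|_4$. Applying one bound of \eqref{c2} to each piece, we obtain
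$$\|f(t)\|_2\le C+CG(t)\,\mathcal N_t(\omega(t)).$$
Both propagators are contractions for the norm $\mathcal N_t$. So for $t\le t_0$ formula \eqref{duh} gives
$$\mathcal N_t(\omega(t))\le\mathcal N_t(\Gamma_0)+\mathcal N_t(\Ri\theta_0)+2\int_0^{t_0}\mathcal N_t(f(\tau))\,d\tau.$$
By \eqref{real} and the inequalities of Cauchy-Schwarz and Minkowski,
\begin{equation}\label{Y}
Y(t_0)\le Ct_0+C\|G\|_{L^2(0,t_0)}\big(1+Y(t_0)\big).
\end{equation}

By compactness there is $N$ such that each of $\Gamma_0$ and $\Ri\theta_0$ is the sum of a function of $L^2$ norm at most $\varepsilon_0/4$ and a function of $L^4$ norm at most $N/2$. As long as $Y(t_0)\le\varepsilon_0/4$, formula \eqref{duh} shows that $\|u\|_{H^1}\le C$ on $[0,t_0]$ and that Lemma \ref{Lsm}(a) applies there. By Step 1, $\|G\|_{L^2(0,t_0)}$ is then bounded by a quantity which tends to zero with $t_0$, uniformly on $\mathcal D$. Thus there is $T_0>0$, independent of the data, such that \eqref{Y} improves $Y(t_0)\le\varepsilon_0/4$ to $Y(t_0)\le\varepsilon_0/8$ whenever $t_0\le T_0$. By continuity $Y(T_0)\le\varepsilon_0/8$, and so $\|\Gamma\|_2\le C$ on $[0,T_0]$.

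\emph{Step 3: later times.} Let $Z(t)=e+\sup_{\tau\le t}\|\Gamma(\tau)\|_2$, so that $\|u(\tau)\|_4\le CZ(t)$ for $\tau\le t$. For $T_0\le t\le T$, estimate \eqref{nash} yields
$$\|\theta(t)\|_\infty\le C+C\int_0^t\min\{\tau^{-1},\tau^{-\frac12}Z(t)\}\,d\tau\le C\ln Z(t).$$
By \eqref{c1} and \eqref{Gam}, $Z(t)\le C+C\int_{T_0}^tZ\ln Z\,d\tau$. Hence $Z(T)\le C$. The bound for $\theta$ now follows from \eqref{nash}.
\end{proof}

Under a finite integrability assumption, the source $f$ is integrable in time with values in $L^\infty$. This fact is also the basis of Section \ref{s4}.

\begin{Pros}\label{P2}
Assume in addition that $\|\omega_0\|_{16}+\|\Ri\theta_0\|_{16}$ is bounded on $\mathcal D$. Then
\begin{equation}\label{key}
\|u\|_{L^\infty_TC^{7/8}}+\sup_{j\ge-1}2^{j/4}\|\Delta_j\theta\|_{L^1_TL^\infty}+\int_0^T\big(\|f\|_2+\|f\|_\infty\big)\,dt\le C.
\end{equation}
Consequently, for $t\le T$ and $2\le p\le\infty$,
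\begin{equation}\label{Lp}
\|\omega(t)\|_p+\|\Ri\theta(t)\|_p\le\|\omega_0\|_p+3\|\Ri\theta_0\|_p+C.
\end{equation}
\end{Pros}

\begin{proof}
Bernstein's inequality gives $\|\Delta_j\Ri\theta_0\|_\infty\le C2^{j/8}$. By Lemma \ref{Lan}, the hypothesis of Lemma \ref{Lsm}(b) holds with $B\le C$. By \eqref{c1} and Proposition \ref{P1}, $\|f\|_{16}\le C+C\|\theta\|_\infty\|\omega\|_{16}$. Let $U(t)=1+\|u\|_{L^\infty(0,t;C^{7/8})}$. Using $W^{1,16}\hookrightarrow C^{7/8}$, \eqref{duh}, Gronwall's inequality and \eqref{sm1}, we get
$$U(t)\le C\Big(1+\sup_{\tau\le t}\|\omega(\tau)\|_{16}\Big)\le C\exp\Big(C\int_0^t\|\theta\|_\infty\,d\tau\Big)\le C\exp\big(CtU(t)^2\big).$$
By continuity, $U$ and $\int_0^t\|\theta\|_\infty\,d\tau$ are bounded up to a time $T_1>0$ independent of the data. After $T_1$, Proposition \ref{P1} bounds $\|\theta\|_\infty$. Therefore $\|\theta\|_{L^1_TL^\infty}+\|u\|_{L^\infty_TW^{1,16}}\le C$.

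The second term of \eqref{key} is now bounded by \eqref{sm2} and \eqref{en}. It controls $\|\theta\|_{L^1_TC^{1/5}}$, so the third term is bounded by \eqref{c1}, \eqref{c3} and $\|\Ri u_2\|_\infty\le C\|u\|_{W^{1,16}}$. Finally, \eqref{Lp} follows from \eqref{Gam}.
\end{proof}

\subsection{Existence}\label{ex}
Let $\mathcal D$ be a sequence of $H^\infty$ data converging to $(u_0,\theta_0)$ in $H^1\times L^2$. By \eqref{en} and Proposition \ref{P1}, the solutions are bounded in the class of $H^1$ solutions on every $[0,T]$, and $\partial_tu$ is bounded in $L^\infty_TH^{-1}$. Along a subsequence, the velocities converge in $C([0,T];L^2_{loc})$ and the temperatures converge weakly, for every $T$. This suffices to pass to the limit in $u\otimes u$ and $u\theta$. Taking the data $(S_nu_0,S_n\theta_0)$, we obtain (i).

Under the assumptions of (ii), Proposition \ref{P2} applies to these data. The limit satisfies $\omega,\Ri\theta\in L^\infty_TL^\infty$ and $\sup_j2^{j/4}\|\Delta_j\theta\|_{L^1_TL^\infty}<\infty$. Hence $\theta\in L^1_TC^{1/5}$ and $f\in L^1_TL^2$. Lemma \ref{Llin} and (F2) give $\theta,\Gamma\in C([0,T];L^2)$. Since also $u\in C([0,T];L^2)$, we conclude that $u\in C([0,T];H^1)$.

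\subsection{Uniqueness}
Let $(u,\theta)$ be the solution just constructed under the assumptions of (ii). Lemma \ref{Lsm}(a) with $\omega'=0$ gives $t\|\nabla\theta\|_4\in L^2(0,T)$. Let $(\widetilde u,\widetilde\theta)$ be any $H^1$ solution with the same data. The differences $\delta u=\widetilde u-u$ and $\delta\theta=\widetilde\theta-\theta$ solve
\begin{align*}
\partial_t\delta u+\widetilde u\cdot\nabla\delta u+\nabla\delta p&=\delta\theta\,e_2-\delta u\cdot\nabla u,\\
\partial_t\delta\theta+\widetilde u\cdot\nabla\delta\theta+\Lambda\delta\theta&=\gamma\,\delta u_2-\delta u\cdot\nabla\theta.
\end{align*}
Set $X=\|\delta u\|_2^2$ and $Y=\|\delta\theta\|_2^2$, both of which are bounded. The first equation holds in $L^\infty_TH^{-1}$ and may be tested with $\delta u$. Following Yudovich, for $2\le p<\infty$ we estimate
$$\int|\nabla u||\delta u|^2\,dx\le\|\nabla u\|_p\|\delta u\|_2^{2-\frac4p}\|\delta u\|_4^{\frac4p}\le CpX^{1-\frac2p}.$$
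The choice $p=2\ln(e+1/X)$ leads to
\begin{equation}\label{X}
X'\le2\sqrt{XY}+C\mm(X).
\end{equation}
In particular $X'\le C\sqrt X$, so the nondecreasing function $Z(t)\triangleq\sup_{0<\tau\le t}\tau^{-2}X(\tau)$ is bounded.

This vanishing of $\delta u$ at $t=0$ compensates for the singularity of $\nabla\theta$. Indeed, $\|\delta u\cdot\nabla\theta\|_{4/3}\le t\|\nabla\theta\|_4\sqrt Z$ belongs to $L^2(0,T)$. Lemma \ref{Llin} and $\|\delta\theta\|_4\le C\|\Lambda^{1/2}\delta\theta\|_2$ give $Y'\le CY+C(1+t^2\|\nabla\theta\|_4^2)Z$, whence
$$Y(t)\le\overline Y(t)\triangleq C\int_0^t\big(1+\tau^2\|\nabla\theta\|_4^2\big)Z\,d\tau.$$
We integrate \eqref{X} and use $\mm(\tau^2Z)\le2\tau^2\ln(e+\tau^{-2})\mm(Z)$ to get
$$t^{-2}X(t)\le\sqrt{Z(t)\overline Y(t)}+C\int_0^t\ln(e+\tau^{-2})\,\mm(Z)\,d\tau.$$
The right side is nondecreasing, so it bounds $Z(t)$. By Young's inequality,
$$Z(t)\le C\int_0^t\big(\ln(e+\tau^{-2})+\tau^2\|\nabla\theta\|_4^2\big)\,\mm(Z(\tau))\,d\tau.$$
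The weight is integrable and $\int_0^1d\rho/\mm(\rho)=\infty$. Osgood's lemma \cite[Lemma 3.4]{BCD} gives $Z=0$, and then $Y=0$. This proves (ii).

\subsection{Necessity}
Let $(u,\theta)$ be an $H^1$ solution with $\omega\in L^\infty((0,T)\times\R^2)$. By weak continuity in time, $\omega(t)\in L^\infty$ for every $t\in[0,T]$, including $t=0$. Moreover $u\in L^\infty_TC^{7/8}$, and $\|\theta(t)\|_\infty\le C/t$ by \eqref{nash}. For $j\ge0$ we have
$$(\partial_t+u\cdot\nabla)\Delta_j\Gamma=\gamma\Delta_j\Ri u_2-[\Delta_j,u\cdot\nabla]\omega-[\Delta_j\Ri,u\cdot\nabla]\theta.$$
By \eqref{c4}, the right side is bounded by $C2^{j/8}(1+\min\{t^{-1},2^j\})$. Also $\|\Delta_j\Gamma(T)\|_\infty\le C$. Solving backward from $T$, we find
$$\|\Delta_j\Ri\theta_0\|_\infty\le\|\Delta_j\Gamma_0\|_\infty+C\le C(1+j)2^{j/8}\le C2^{j/4}.$$
Lemma \ref{Lan} gives $\|\Delta_j\theta_0\|_\infty\le C2^{3j/4}$. By Lemma \ref{Lsm}(b), $\theta\in L^1_TC^{1/5}$, and so $f\in L^1_T(L^2\cap L^\infty)$.

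Choose $t$ with $\theta(t)\in C^{1/5}\cap L^2$. Then $\Ri\theta(t)$ and $\Gamma(t)$ are bounded. By \eqref{Gam} and (F2), $\|\Gamma_0\|_\infty\le\|\Gamma(t)\|_\infty+\int_0^t\|f\|_\infty\,d\tau<\infty$. Thus $\Ri\theta_0=\Gamma_0-\omega_0$ is bounded, and Theorem \ref{Th1} is proved. \qed

\section{The proof of Theorem \ref{Th2}}\label{s4}

We choose $\theta_0$ so that $\Gamma_0$ is, up to a bounded function, a sum of unstable vortices of decreasing size and increasing strength. A small deformation of one vortex strains the next larger one and excites its instability. We show that the phase of the deformation survives along the whole chain.

In this section we identify $\R^2$ with $\mathbb C$, so that $\K(x)=i/(2\pi\overline x)$. For $h\in\mathbb C$, the real vector field $y\mapsto h\overline y$ is a divergence-free strain. We write $y=re^{i\vartheta}$ and $B_R=B(0,R)$. The letter $C$ denotes absolute constants.

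\subsection{An unstable vortex}
Let $\Hh=\dot H^{-1}$ be the space of curls $w$ of divergence-free fields $v\in L^2$, with $\|w\|_\Hh=\|v\|_2$. We have $\|\nabla\cdot F\|_\Hh\le\|F\|_2$. If $\omega_*\in C_c^\infty(B_2)$ is radial with zero mean, then $u_*=\K*\omega_*=\Omega(r)y^\perp$ is supported in $B_2$. The Euler operator linearized at $\omega_*$ is
$$Lw\triangleq-u_*\cdot\nabla w-v\cdot\nabla\omega_*.$$
We smooth a piecewise constant vortex, as in \cite{CFMS}. We also need its most unstable mode to be simple and to be excited by a strain.

\begin{lemma}\label{Lsp}
There exist such an $\omega_*$, a number $\sigma\in\mathbb C$ with $\mu\triangleq\re\sigma>0$, a function $\psi=\psi_0(r)e^{-2i\vartheta}\in C_c^\infty(B_2)$ and $c_0\in\mathbb C\setminus\{0\}$ such that, for all $a,h\in\mathbb C$ and $s\ge0$,
\begin{gather}
L\psi=\sigma\psi,\qquad\int y^2\re(a\psi)\,dy=a,\qquad\|e^{sL}\|_{\Hh\to\Hh}\le Ce^{\mu s},\label{sp1}\\
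\big\|e^{sL}\big(-(h\overline y)\cdot\nabla\omega_*\big)-\re(c_0he^{\sigma s}\psi)\big\|_\Hh\le C|h|e^{3\mu s/4}.\label{sp2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. For small $\varepsilon>0$ put
$$\omega_*(r)=3\chi\Big(\frac{r-1}\varepsilon\Big)-\chi\Big(\frac{r/\sqrt3-1}\varepsilon\Big).$$
The mean vanishes by scaling. The measure $\omega_*'\,dr$ has mass $-3$ in a layer near $r=1$ and mass $1$ in a layer near $r=\sqrt3$.

\emph{Step 1: reduction to angular modes.} The flow of $u_*$ has Lipschitz constant $O(1+|s|)$, so $-u_*\cdot\nabla$ generates a group of norm $O(1+|s|)$ on $\Hh$. The operator $w\mapsto v\cdot\nabla\omega_*$ maps $\Hh$ boundedly into the mean-zero functions of $L^2(B_2)$, and is therefore compact on $\Hh$. Hence the essential growth bound of $e^{sL}$ is at most $0$. By \cite[Proposition IV.2.12 and Theorem V.3.1]{EN}, the spectrum of $L$ in $\{\re\lambda\ge\frac15\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, and $e^{sL}=O(e^{s/5})$ on the complementary spectral subspace.

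Since $L$ commutes with rotations, the generalized eigenspaces split into angular modes $e^{-ik\vartheta}$. On the mode $k=0$ we have $L=0$, and negative $k$ are obtained by conjugation. Let $k\ge1$. On this mode,
$$(\lambda-ik\Omega)w=-v\cdot\nabla\omega_*+(\lambda-L)w.$$
By induction along Jordan chains, every generalized eigenfunction has the form
\begin{equation}\label{form}
w=r^{-1}\omega_*'(r)G(r)e^{-ik\vartheta},\qquad G\in L^2(|\omega_*'|\,dr).
\end{equation}
Put $\varkappa(r,\rho)=\min\{r/\rho,\rho/r\}$. The stream function of \eqref{form} is $-\frac1{2k}e^{-ik\vartheta}\int\varkappa^kG\omega_*'\,d\rho$. It follows that $L$ acts on $G$ as $iM_k$, where
$$M_kG(r)=k\Omega(r)G(r)+\frac12\int_0^\infty\varkappa(r,\rho)^kG(\rho)\omega_*'(\rho)\,d\rho.$$

\emph{Step 2: $k\ge3$.} In $L^2(|\omega_*'|\,dr)$, the skew-adjoint part of $M_k$ has the kernel $\frac14\varkappa^k\big(\operatorname{sgn}\omega_*'(\rho)-\operatorname{sgn}\omega_*'(r)\big)$. It vanishes when $r$ and $\rho$ lie in the same layer. Its norm is thus at most
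$$\frac{\sqrt3}2\Big(\frac{1+\varepsilon}{\sqrt3(1-\varepsilon)}\Big)^3=\frac16+O(\varepsilon).$$
So for small $\varepsilon$ no $iM_k$ with $k\ge3$ has an eigenvalue in $\{\re\lambda\ge\frac15\}$.

\emph{Step 3: $k=1,2$.} Parametrize the layers by $r=1+\varepsilon\tau$ and $r=\sqrt3(1+\varepsilon\tau)$. Then $M_k$ acts on the fixed space $L^2(3|\chi'|d\tau)\oplus L^2(|\chi'|d\tau)$. As $\varepsilon\to0$, $\Omega$ tends uniformly to $1$ on the first layer and to $0$ on the second, and $M_k$ converges in operator norm. On pairs of mean-zero functions the limit is $\operatorname{diag}(k,0)$. On pairs of constants it is
$$\begin{pmatrix}k-\frac32&\frac12\,3^{-k/2}\\[2pt]-\frac32\,3^{-k/2}&\frac12\end{pmatrix}.$$
For $k=1$ this matrix is nilpotent. For $k=2$ its eigenvalues are $\frac12\mp\frac i{2\sqrt3}$, with eigenvectors $(1,\mp i\sqrt3)$.

By perturbation theory, for small $\varepsilon$ the only eigenvalues of $L$ in $\{\re\lambda\ge\frac15\}$ are a simple eigenvalue $\sigma=\frac1{2\sqrt3}+\frac i2+o(1)$ in the mode $k=2$ and its conjugate. In particular $\frac15<\frac34\mu$. The eigenfunction $\psi$ is smooth by elliptic regularity. If it is normalized so that $G\to(1,-i\sqrt3)$, then
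$$\int y^2\psi\,dy=2\pi\int r^2G\omega_*'\,dr\longrightarrow-6\pi(1+i\sqrt3)\ne0.$$
We may therefore renormalize it so that $\int y^2\psi\,dy=2$, and \eqref{sp1} follows.

Finally, $(h\overline y)\cdot\nabla\omega_*=\re(h\,r\omega_*'e^{-2i\vartheta})$. The function $r\omega_*'e^{-2i\vartheta}$ corresponds to $G=r^2\to(1,3)$, which is not a multiple of $(1,i\sqrt3)$. Its spectral projection onto $\psi$ is thus nonzero for small $\varepsilon$. This gives \eqref{sp2}, and we fix $\varepsilon$.
\end{proof}

The next lemma describes this vortex in an external field. Its proof is a bootstrap of the kind used for nonlinear instability in \cite{BGS,Lin}.

\begin{lemma}\label{Lone}
There is an absolute constant $\delta\in(0,1)$ with the following property. Let $E$ be smooth and divergence-free, and let $W=\omega_*+w$ be a smooth compactly supported solution on $[0,S]$ of
\begin{equation}\label{W}
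\partial_sW+(\K*W+E)\cdot\nabla W=0,\qquad w(0)=\re(a\psi).
\end{equation}
Let $h:[0,S]\to\mathbb C$ be continuous, let $\beta(s)=\sup_{y\in B_3}|E(s,y)-h(s)\overline y|$, and let
$$A=a+c_0\int_0^Se^{-\sigma\tau}h\,d\tau,\qquad\alpha\ge|a|+\int_0^Se^{-\mu\tau}(|h|+\beta)\,d\tau.$$
If $s\le S$ and $\alpha e^{\mu s}\le\delta$, then $\supp W(s)\subset B_3$, $\|w(s)\|_\infty\le C\alpha e^{\mu s}$ and, for $1\le q\le\frac43$,
\begin{equation}\label{one}
\|w(s)-\re(Ae^{\sigma s}\psi)\|_\Hh\le C(\alpha e^{\mu s})^2+C\int_0^S\big(e^{\mu(s-\tau)/q}|h|+e^{\mu(s-\tau)}\beta\big)\,d\tau.
\end{equation}
\end{lemma}

\begin{proof}
Let $v=\K*w$ and $\epsilon=3|h|+\beta$, so that $|E|\le\epsilon$ on $B_3$ and $\int_0^s\epsilon\,d\tau\le3\alpha e^{\mu s}$. Suppose that $\supp W\subset B_3$ on $[0,s]$. Let $N_1$ and $N_2$ be the suprema over $[0,s]$ of $e^{-\mu\tau}\|v\|_2$ and $e^{-\mu\tau}\|w\|_\infty$. We have
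$$\partial_sw+(u_*+v+E)\cdot\nabla w=-(v+E)\cdot\nabla\omega_*,\qquad\|v\|_\infty\le C\|v\|_2^{\frac12}\|w\|_\infty^{\frac12}.$$
Hence $N_2\le C\alpha+C\sqrt{N_1N_2}$, and so $N_2\le C(\alpha+N_1)$. Next, Duhamel's formula reads
$$w(s)=\re(ae^{\sigma s}\psi)-\int_0^se^{(s-\tau)L}(E\cdot\nabla\omega_*)\,d\tau-\int_0^se^{(s-\tau)L}\nabla\cdot\big((v+E)w\big)\,d\tau.$$
The $\Hh$ norm of the last term is at most
$$C\int_0^se^{\mu(s-\tau)}(N_1e^{\mu\tau}+\epsilon)N_2e^{\mu\tau}\,d\tau\le C(\alpha+N_1)^2e^{2\mu s}.$$
Thus $N_1\le C\alpha+C(\alpha+N_1)^2e^{\mu s}$. Since $u_*$ is tangent to circles, the radius of $\supp W$ is at most $2+\int_0^s(\|v\|_\infty+\epsilon)\,d\tau\le2+C(\alpha+N_1)e^{\mu s}$. For small $\delta$, a continuity argument gives $N_1+N_2\le C\alpha$ and $\supp W\subset B_{5/2}$ as long as $\alpha e^{\mu s}\le\delta$.

To get \eqref{one}, write $E=h\overline y+(E-h\overline y)$ in the first integral and use Lemma \ref{Lsp}. The errors involving $h$ are $C\int_0^se^{3\mu(s-\tau)/4}|h|\,d\tau$ and $C\int_s^Se^{\mu(s-\tau)}|h|\,d\tau$. In both, the exponential is at most $e^{\mu(s-\tau)/q}$.
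\end{proof}

\subsection{The initial data}
Let $\eta\in(0,\frac18]$ be a small absolute constant, fixed in \eqref{eta} below. Set
\begin{gather*}
q=\frac1{1-2\eta},\qquad P=\frac{2+2\eta}\eta,\qquad\text{so that}\quad P\Big(1-\frac1q\Big)=2\eta P=4+4\eta,\\
\lambda_n=q^n,\quad r_n=\frac1{n!},\quad d_n=n^\eta r_n,\quad\ell_n=(\ln n)^2,\quad t_n=\frac{\ell_n}{\lambda_n},\quad s_n=\frac{P+1}\mu\ln n.
\end{gather*}
The $n$-th vortex has strength $\lambda_n$ and size $r_n$, and is centered at the point $d_n$ of the real axis. Let $n_0$ be a large even integer, chosen last, and let $M>n_0$ and $\phi\in\R/2\pi\mathbb Z$. All indices of vortices range over $n_0,\dots,M$. With $\mathsf cy\triangleq\overline y$, define
$$\xi_n^0(x)=(-1)^n\lambda_n\big(\omega_*+\re(a_n\psi)\big)\Big(\mathsf c^n\frac{x-d_n}{r_n}\Big),\qquad a_M=M^{-P}e^{i\phi},\quad a_n=0\ \ (n<M).$$
Fix $\chi_0\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and take
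$$u_0=0,\qquad\theta_0^{M,\phi}=\sum_{n=n_0}^M\Lambda\Phi_n,\qquad\Phi_n(x)=\chi_0(x_1)\int_{-\infty}^{x_1}\xi_n^0(\tau,x_2)\,d\tau.$$
The gradient of $\Phi_n\in C_c^\infty$ is bounded by $C\lambda_n$ and is supported in a set of measure $Cr_n$. Hence $\|\Lambda\Phi_n\|_p\le C_p\lambda_nr_n^{1/p}$ for $1<p<\infty$, which is summable in $n$. So, as $M\to\infty$,
\begin{equation}\label{conv}
\theta_0^{M,\phi}\longrightarrow\theta_0\quad\text{in every }L^p,\ 1<p<\infty,\ \text{uniformly in }\phi,
\end{equation}
and the limit $\theta_0$ does not depend on $\phi$. Moreover, Proposition \ref{P2} applies to the set of all these data, as $n_0$, $M$ and $\phi$ vary.

Let $(u,\theta)$ be the smooth solution with data $(0,\theta_0^{M,\phi})$. Let $\xi_n$ be the transport of $\xi_n^0$ by $u$, and put
$$U_n=\K*\xi_n,\qquad b=u-\sum_nU_n.$$
At all times $\xi_n$ has zero mean, $\|\xi_n\|_1\le C\lambda_nr_n^2$ and $\|U_n\|_\infty\le C\lambda_nr_n$.

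We have $\Gamma_0=\sum_n\partial_1\Phi_n$, so $|\Gamma_0-\sum_n\xi_n^0|\le C\sum_n\lambda_nr_n$. By \eqref{Gam} and \eqref{key}, both $\Gamma-\sum_n\xi_n$ and $b$ are uniformly bounded for $t\le1$. The curl of $b$ is $\Gamma-\sum_n\xi_n-\Ri\theta$, and \eqref{en} and \eqref{key} give
$$\int_0^t\|\Ri\theta\|_\infty\,d\tau\le C_\eta\sum_{j\ge-1}\min\{2^jt,2^{-j/4}\}\le C_\eta t^{\frac15}.$$
The classical log-Lipschitz estimate therefore yields, for $t\le1$,
\begin{equation}\label{b}
|b(t,x)-b(t,x')|\le g(t)\,\mm(|x-x'|),\qquad\int_0^tg\,d\tau\le C_\eta t^{\frac15}.
\end{equation}
This is the only information on the temperature that the construction uses.

Here and below $C_\eta$ depends only on $\eta$ and $\gamma$. We write $X\lessapprox Y$ for $X\le C_\eta(\ln n)^CY$. All such bounds are uniform in $n_0$, $M$ and $\phi$. We take $n_0$ so large that $t_n\le1$ is decreasing for $n\ge n_0$, and that a negative power of $n$ absorbs these factors whenever needed. We shall often use that, for each fixed $k\ge0$,
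\begin{equation}\label{sums}
\sum_{m\le n}\lambda_mm^{-k}\le C_{\eta,k}\lambda_nn^{-k},\qquad\sum_{m>n}\lambda_mr_m\le\frac{C\lambda_nr_n}n,\qquad\int_0^{t_n}g\,dt\le C_{\eta,k}n^{-k},
\end{equation}
and that $\mm(\rho)\le Cn^2\rho$ for $\rho\ge r_n$.

\subsection{Interaction of the vortices}
Define a reference point $z(t)$ and centers $z_n(t)$ by
$$z'=u(t,z),\quad z(0)=0;\qquad z_n'=(u-U_n)(t,z_n),\quad z_n(0)=d_n.$$
With $s=\lambda_nt$, define $W_n=\omega_*+w_n$ and $E_n$ by
\begin{align*}
\xi_n(t,z_n+r_n\mathsf c^ny)&=(-1)^n\lambda_nW_n(s,y),\\
(u-U_n)(t,z_n+r_n\mathsf c^ny)-(u-U_n)(t,z_n)&=\lambda_nr_n\,\mathsf c^nE_n(s,y).
\end{align*}
The Biot-Savart law is invariant under the reflection
\begin{equation}\label{refl}
\xi(x)\mapsto-\xi(\overline x),\qquad U(x)\mapsto\overline{U(\overline x)}.
\end{equation}
Hence every $W_n$ solves \eqref{W} with $E=E_n$ and $a=a_n$. Note that $\|W_n\|_1+\|w_n\|_1\le C$ at all times. We first check that the vortices stay apart.

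\begin{lemma}\label{Lgeo}
For $t\le t_n$ and $m>n$ we have
\begin{equation}\label{geo}
\supp\xi_n\subset B(z_n,\ell_n^2r_n),\quad|z_n-z-d_n|\le n^{-\eta}d_n,\quad\supp\xi_m\subset B(z,n^{-\eta}d_n).
\end{equation}
The field $U_n$ is harmonic in $B(z,d_n/2)$, where it satisfies
\begin{equation}\label{far}
|\nabla^kU_n|\lessapprox\lambda_nn^{-3\eta}d_n^{1-k}\|w_n\|_1,\qquad k=0,1,2.
\end{equation}
Moreover, $R_n(s)\triangleq\max\{|y|:y\in\supp W_n(s)\}$ obeys
\begin{equation}\label{rad}
R_n(s')\le R_n(s)+C(s'-s)+1,\qquad0\le s\le s'\le\ell_n.
\end{equation}
\end{lemma}

\begin{proof}
First, \eqref{geo} implies \eqref{far}. Indeed, the radial part of $\xi_n$ generates no velocity outside $B(z_n,2r_n)$. The remainder has zero mean and lies at distance at least $d_n/4$ from $B(z,d_n/2)$. So $|\nabla^kU_n|\le C\lambda_nr_n^2\|w_n\|_1\cdot\ell_n^2r_n\cdot d_n^{-2-k}$ there.

We prove \eqref{geo} by upward induction on $n$ and continuity in $t$. Assume it for the smaller indices, and for $n$ up to some time $t\le t_n$. By \eqref{far} and \eqref{sums}, the gradient of $\sum_{m<n}U_m$ is $\lessapprox\lambda_nn^{-3\eta}$ on $B(z,2d_n)$. If $X(t)$ is either $z_n(t)$ or a particle in $\supp\xi_m$ with $m>n$, then
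$$|X'-z'|\lessapprox\lambda_nn^{-3\eta}d_n+\lambda_nr_n/n+n^2g\,d_n.$$
Thus $X-z$ moves by $\lessapprox n^{-3\eta}d_n$. Initially $\supp\xi_m\subset B(0,Cd_n/n)$, so the last two assertions of \eqref{geo} are strictly improved. If $X$ is a particle in $\supp\xi_n$, then
$$|X'-z_n'-U_n(X)|\lessapprox\big(\lambda_nn^{-3\eta}+\lambda_n/n+n^2g\big)r_n.$$
For large $n_0$ the time integral of the left side is at most $r_n$. Since $|U_n|\le C\lambda_nr_n$, we get \eqref{rad}. Hence $R_n\le3+C\ell_n\le\ell_n^2/2$, which closes the argument.
\end{proof}

The main part of $E_n$ is the strain produced by the quadrupole moment of the next smaller vortex. Define
\begin{gather*}
Q_n(s)=\int y^2W_n\,dy=\int y^2w_n\,dy,\qquad\kappa_n=\frac3{2\pi}\Big(\frac{r_{n+1}}{d_n}\Big)^4,\\
h_n(s)=iq\kappa_nQ_{n+1}(qs)\ \ (n<M),\qquad h_M=0,\qquad\beta_n(s)=\sup_{y\in B_3}|E_n(s,y)-h_n(s)\overline y|.
\end{gather*}
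Note that $\kappa_n$ is comparable to $n^{-4-4\eta}=n^{-2\eta P}$.

\begin{Pros}\label{P3}
For all $n$ and $0\le s\le s_n$,
\begin{equation}\label{hb}
|h_n(s)|\lessapprox n^{-2\eta P}\min\big\{1,\ n^{\frac\eta2-P}e^{\mu qs}\big\},\qquad\int_0^se^{-\mu\tau}\beta_n\,d\tau\lessapprox n^{-P-\frac\eta2}.
\end{equation}
\end{Pros}

\begin{proof}
We argue by continuity. Assume that
\begin{equation}\label{boot}
\|w_m(\lambda_mt)\|_1\le m^{\frac\eta2-P}e^{\mu\lambda_mt}\qquad\text{for all }m\text{ and all }t\le t_*.
\end{equation}
This holds strictly at $t=0$. We prove \eqref{hb} for $s\le\min\{s_n,\lambda_nt_*\}$, and then improve \eqref{boot}.

Fix $n$. By \eqref{refl}, which preserves \eqref{b}, we may assume that $n$ is even. Write $t=s/\lambda_n$, $\mathcal X=n^{\frac\eta2-P}e^{\mu s}$ and $J=\lceil P\rceil$. Since $q^Js_n\le\ell_n$, Lemma \ref{Lgeo} applies at time $t$ to all indices up to $n+J$. In particular $|Q_{n+1}|\lessapprox\|w_{n+1}\|_1$, and the first bound in \eqref{hb} follows. Using $\min\{1,x\}\le x^{q^{-j}}$, we also get
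\begin{equation}\label{wj}
\|w_{n+j}(\lambda_{n+j}t)\|_1\le Cn^{P(1-q^{-j})}\mathcal X\le Cn^{4+4\eta+(4-4\eta)(j-1)}\mathcal X,\qquad j\ge1,
\end{equation}
because $P(1-q^{-j})=(4+4\eta)\sum_{0\le l<j}q^{-l}$ and $(4+4\eta)/q\le4-4\eta$. In particular $|h_n|\lessapprox\mathcal X$.

\emph{Step 1: the background and the larger vortices.} By \eqref{b}, the field $b$ contributes at most $Cn^2g(t)/\lambda_n$ to $\beta_n$. By \eqref{sums}, the integral of this in $s$ is $\lessapprox n^{-P-1}$. By \eqref{far}, \eqref{boot} and \eqref{sums}, the vortices $m<n$ contribute
$$\lessapprox\lambda_n^{-1}\sum_{m<n}\lambda_mm^{-3\eta+\frac\eta2-P}e^{\mu s}\lessapprox n^{-3\eta}\mathcal X.$$
This proves \eqref{hb} for $n=M$. In Steps 2 and 3 we take $n<M$.

\emph{Step 2: moments of the smaller vortices.} Put $\widetilde\xi_m=\xi_m-(-1)^m\lambda_m\omega_*((\cdot-z_m)/r_m)$ for $n<m\le n+J$, and $\widetilde\xi_m=\xi_m$ for $m>n+J$. By the mean value property, the subtracted term integrates to zero against harmonic functions. For $k=1,2$ let
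$$\Xi_k=\sum_{m\ge n+k}\xi_m,\qquad I_k=\int x\,\Xi_k\,dx,\qquad\Sigma_k=\sum_{m\ge n+k}\int|x-z|^2|\widetilde\xi_m|\,dx.$$
For $m=n+j$ with $j\le J$ we have $\supp\widetilde\xi_m\subset B(z,2d_m)$. By \eqref{wj}, the corresponding term of $\Sigma_k$ is at most
$$4d_m^2\lambda_mr_m^2\|w_m\|_1\lessapprox\lambda_nd_n^4\,n^{-4j-2\eta}\|w_m\|_1\lessapprox\lambda_nd_n^4\,n^{2\eta-4\eta(j-1)}\mathcal X.$$
The terms with $m>n+J$ add up to $\lessapprox\lambda_nd_n^4n^{-2J}$. Since $\mathcal X\ge n^{-P}$, we obtain
\begin{equation}\label{Sig}
\Sigma_1\lessapprox n^{2\eta}\lambda_nd_n^4\mathcal X,\qquad\Sigma_2\lessapprox n^{-2\eta}\lambda_nd_n^4\mathcal X.
\end{equation}

We have $I_k(0)=0$. As $\K$ is odd, $\int(\K*\Xi_k)\,\Xi_k\,dx=0$. Therefore
$$I_k'=\int(V_k+b)\,\Xi_k\,dx,\qquad V_k\triangleq\sum_{m<n+k}U_m.$$
The field $V_k$ is harmonic in $B(z,d_{n+k-1}/2)$. So in its integral we may replace each $\xi_m$ by $\widetilde\xi_m$, and then expand $V_k$ at $z$ to first order. Using \eqref{far}, \eqref{b} and $\int\Xi_k\,dx=0$, we find
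$$|I_k'|\lessapprox\lambda_nn^{-3\eta}\Big(|I_k|+\frac{\Sigma_k}{d_{n+k-1}}\Big)+n^2g\,\lambda_nd_n^3.$$
Gronwall's inequality, \eqref{sums} and \eqref{Sig} give
\begin{equation}\label{imp}
d_n|I_1|+d_{n+1}|I_2|\lessapprox n^{-\eta}\lambda_nd_n^4\mathcal X.
\end{equation}

\emph{Step 3: the strain of the smaller vortices.} On $B(z_n,3r_n)$ the field $\K*\Xi_1$ is antiholomorphic, and
$$\partial_{\overline x}(\K*\Xi_1)(x)=-\frac i{2\pi}\overline{\int\varphi(x')\,\Xi_1(x')\,dx'},\qquad\varphi(x')\triangleq(x-x')^{-2}.$$
On $B(z,d_n/2)$ we have $|\varphi^{(k)}|\le Cd_n^{-2-k}$ for $k\le3$. Replace each $\xi_m$ by $\widetilde\xi_m$. Expand $\varphi$ at $z_{n+1}$ to second order for $m=n+1$, and at $z$ to first order for $m\ge n+2$. This gives
\begin{align*}
\int\varphi\,\Xi_1\,dx'={}&-\frac{3\lambda_{n+1}r_{n+1}^4\overline{Q_{n+1}(qs)}}{(x-z_{n+1})^4}+\varphi'(z_{n+1})I_1+\big(\varphi'(z)-\varphi'(z_{n+1})\big)I_2\\
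&+O\Big(d_n^{-5}\int|x'-z_{n+1}|^3|\widetilde\xi_{n+1}|\,dx'+d_n^{-4}\Sigma_2\Big).
\end{align*}
The minus sign and the conjugation appear because $n+1$ is odd. The cubic term is $\lessapprox\lambda_n(r_{n+1}/d_n)^5\|w_{n+1}\|_1\lessapprox n^{-1}\lambda_n\mathcal X$. By \eqref{Sig} and \eqref{imp}, the terms containing $I_1$, $I_2$ and $\Sigma_2$ are $\lessapprox n^{-\eta}\lambda_n\mathcal X$. Finally, $x-z_{n+1}=d_n(1+O(n^{-\eta}))$ by \eqref{geo}. Therefore
$$|\partial_{\overline x}(\K*\Xi_1)-\lambda_nh_n(s)|\lessapprox n^{-\eta}\lambda_n\mathcal X\qquad\text{on }B(z_n,3r_n).$$
Integrating from $z_n$, we see that the smaller vortices contribute $h_n\overline y$ to $E_n$, up to an error $\lessapprox n^{-\eta}\mathcal X$. Together with Step 1 and $s_n\lessapprox1$, this proves the second bound in \eqref{hb}.

\emph{Step 4: improvement of \eqref{boot}.} By \eqref{hb}, $|h_n(s)|\lessapprox n^{\frac\eta{2q}-P}e^{\mu s}$. So Lemma \ref{Lone} applies to $W_n$ with $S=\min\{s_n,\lambda_nt_*\}$ and some $\alpha\lessapprox n^{\frac\eta{2q}-P}$. It gives $\|w_n(s)\|_1\le C\alpha e^{\mu s}$ when $s\le S$ and $\alpha e^{\mu s}\le\delta$. The same bound is trivial when $\alpha e^{\mu s}>\delta$. Since $q>1$, we get $\|w_n(s)\|_1\le\frac12n^{\frac\eta2-P}e^{\mu s}$ for $s\le S$. For $s\ge s_n$ this holds as well, because the right side is then at least $n/2$. Hence \eqref{boot} holds for all times.
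\end{proof}

\subsection{Transmission of the phase}
Put
$$A_n=a_n+c_0\int_0^{s_n}e^{-\sigma s}h_n\,ds,\qquad\alpha_n=|a_n|+\int_0^{s_n}e^{-\mu s}(|h_n|+\beta_n)\,ds.$$
For fixed $M$ the smooth solution depends continuously on $\phi$, and so does $A_n$. Using $\min\{1,x\}\le x^{1/q^2}$ in \eqref{hb}, together with $2\eta+q^{-2}=q^{-1}+4\eta^2$ and $4\eta^2P\ge8\eta$, we find $|h_n(s)|\lessapprox n^{-7\eta}(n^{-P}e^{\mu s})^{1/q}$. Thus, whenever $s\le s_n$ and $\alpha_ne^{\mu s}\le\delta$, Lemma \ref{Lone} gives $\supp W_n(s)\subset B_3$ and
\begin{equation}\label{app}
\|w_n(s)-\re(A_ne^{\sigma s}\psi)\|_\Hh\le C(\alpha_ne^{\mu s})^2+n^{-\frac\eta3}\Big(n^{-P}e^{\mu s}+(n^{-P}e^{\mu s})^{\frac1q}\Big).
\end{equation}

Consecutive growth rates differ only by the factor $q$. Because of this near resonance, the linear stage of one vortex acts on the next with a gain of order $1/\eta$. Its nonlinear stage then only needs an upper bound.

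\begin{Pros}\label{P4}
Let $C_0=1+3|\sigma|/(|c_0|\mu)$. If $\eta$ is small enough, there is $D=D(\eta)\ge1$ such that, for $n_0$ large and all $n_0\le n\le M$,
$$\alpha_n\le C_0|A_n|,\qquad D^{-1}\le n^P|A_n|\le D,$$
and the loop $\phi\mapsto A_n$ has winding number one around the origin.
\end{Pros}

\begin{proof}
We use downward induction. For $n=M$ we have $A_M=M^{-P}e^{i\phi}$, and the claim follows from \eqref{hb}. Assume it for some $n>n_0$, and define $T_n=T_n(\phi)$ by
$$C_0|A_n|e^{\mu T_n}=\delta.$$
Then $T_n$ is continuous in $\phi$, and $|\mu T_n-P\ln n|\le C+\ln D$. So $0<T_n\le s_n\le qs_{n-1}\le\ell_n$ for large $n_0$.

For $0\le s\le T_n$, we test \eqref{app} with a cutoff of $y^2$ and use \eqref{sp1} to get
$$|Q_n(s)-A_ne^{\sigma s}|\le Ce^{2\mu(s-T_n)}+CDn^{-\frac\eta3}e^{\mu(s-T_n)/q}.$$
For $T_n\le s\le\ell_n$, estimate \eqref{rad} and $R_n(T_n)\le3$ give $|Q_n(s)|\le C(1+s-T_n)^2$. Moreover,
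$$\int_{-\infty}^0|A_n|e^{2\eta\mu s}\,ds=\frac{|A_n|}{2\eta\mu}\le e^{-\mu T_n/q}$$
for large $n_0$. Extend $Q_n$ by zero to $s<0$. Once $n_0$ is so large that $DT_nn^{-\eta/3}\le1$, these three estimates yield
\begin{equation}\label{lap}
\int_{-\infty}^{qs_{n-1}}e^{-\mu s/q}\big|Q_n(s)-A_ne^{\sigma s}\mathbf 1_{\{s\le T_n\}}\big|\,ds\le C_1e^{-\mu T_n/q}.
\end{equation}
The constant $C_1$ is absolute: it depends neither on $\eta$ nor on $D$. We now fix
\begin{equation}\label{eta}
\eta=\min\Big\{\frac18,\ \frac\delta{4|\sigma|C_0C_1}\Big\}.
\end{equation}
Let
$$\Theta\triangleq|A_n|e^{2\eta\mu T_n}=\frac\delta{C_0}e^{-\mu T_n/q}=\Big(\frac\delta{C_0}\Big)^{2\eta}|A_n|^{\frac1q}.$$
The right side of \eqref{lap} is at most $\Theta/(4\eta|\sigma|)$. By the definition of $h_{n-1}$,
\begin{equation}\label{rec}
A_{n-1}=ic_0\kappa_{n-1}\int_0^{qs_{n-1}}e^{-\sigma s/q}Q_n(s)\,ds=\frac{ic_0\kappa_{n-1}}{2\eta\sigma}\,A_ne^{2\eta\sigma T_n}(1+\rho_n),\qquad|\rho_n|\le\frac12.
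\end{equation}
The factor $e^{2\eta\sigma T_n}(1+\rho_n)$ has a continuous logarithm on the circle. Hence $A_{n-1}$ and $A_n$ have the same winding number.

By \eqref{rec} and $2\eta P+P/q=P$, the ratio of $(n-1)^P|A_{n-1}|$ to $(n^P|A_n|)^{1/q}$ lies in $[D_1^{-1},D_1]$ for some $D_1=D_1(\eta)\ge1$ independent of $D$. We choose $D=D_1^{1/(2\eta)}$. Then $D_1D^{1/q}=D$, so the two-sided bound passes to $n-1$.

Finally, \eqref{lap} and \eqref{rec} imply
$$\int_0^{s_{n-1}}e^{-\mu s}|h_{n-1}|\,ds\le\frac32\cdot\frac{\kappa_{n-1}\Theta}{2\eta\mu}\le\frac{3|\sigma|}{|c_0|\mu}|A_{n-1}|.$$
By \eqref{hb}, $\int_0^{s_{n-1}}e^{-\mu s}\beta_{n-1}\,ds\le D^{-1}(n-1)^{-P}\le|A_{n-1}|$ for large $n_0$. Thus $\alpha_{n-1}\le C_0|A_{n-1}|$.
\end{proof}

\subsection{Non-uniqueness}
Let $n=n_0$. Define $\widehat s$ by $n^{-P}e^{\mu\widehat s}=n^{-1/8}$, and let $\widehat t=\widehat s/\lambda_n$. This time does not depend on $M$ or $\phi$. Consider the translation invariant quantity
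\begin{align*}
\mathcal F_M(\phi)&\triangleq\iint(x-x')^2\,\xi_n(\widehat t,x)\,|\xi_n(\widehat t,x')|\,dx\,dx'\\
&=\lambda_n^2r_n^6\iint(y-y')^2\,w_n(\widehat s,y)\,|W_n(\widehat s,y')|\,dy\,dy'.
\end{align*}
By Proposition \ref{P4}, $|A_n|e^{\mu\widehat s}\ge D^{-1}n^{-1/8}$ and $\alpha_ne^{\mu\widehat s}\le C_0Dn^{-1/8}\le\delta$. The right side of \eqref{app} at $\widehat s$ is at most $C_\eta n^{-\frac18-\frac\eta{12}}$. We also have $\int(y-y')^2\re(a\psi)\,dy=a$ and $\|W_n\|_1=\|\omega_*\|_1$. Hence, for large $n_0$,
$$\mathcal F_M(\phi)=\lambda_n^2r_n^6\|\omega_*\|_1\,A_ne^{\sigma\widehat s}(1+\rho),\qquad|\rho|\le\frac12.$$
We now fix $n_0$, and with it the limit $\theta_0$ in \eqref{conv}. Then $|\mathcal F_M|\ge c>0$ uniformly in $M$ and $\phi$, and the loop $\mathcal F_M$ has winding number one.

Let $\phi_0\in[0,2\pi)$. For each $M$ we can therefore choose $\phi_M$ such that
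$$\mathcal F_M(\phi_M)\in e^{i\phi_0}[c,\infty).$$
By \eqref{conv} and Subsection \ref{ex}, a subsequence of the corresponding solutions converges to a global $H^1$ solution $(u,\theta)$ with data $(0,\theta_0)$. It satisfies $\omega,\theta\in L^\infty_{loc}([0,\infty);L^p)$ for all $2\le p<\infty$, by \eqref{Lp} and the $L^p$ estimate for \eqref{lin}.

On $[0,\widehat t\,]$ the functions $\xi_{n_0}$ and $|\xi_{n_0}|$ are uniformly bounded and supported in a fixed ball. Both solve the transport equation, with data independent of $M$. By (F2), along our subsequence they converge weakly-$*$ at each time to the unique solutions of the transport equation with velocity $u$ and data $\xi_{n_0}^0$ and $|\xi_{n_0}^0|$. Since $\mathcal F_M$ is a polynomial in their moments, $\mathcal F_M(\phi_M)$ converges to a number determined by $u$ alone. This number lies on $e^{i\phi_0}[c,\infty)$. So different values of $\phi_0$ give different velocities, and Theorem \ref{Th2} is proved. \qed

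\begin{thebibliography}{00}\frenchspacing

\bibitem{BCD} H. Bahouri, J.-Y. Chemin, R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem{BGS} C. Bardos, Y. Guo, W. Strauss, \emph{Stable and unstable ideal plane flows}, Chinese Ann. Math. Ser. B \textbf{23} (2002), 149--164.

\bibitem{BL} J. Bergh, J. L\"ofstr\"om, \emph{Interpolation Spaces. An Introduction}, Springer, 1976.

\bibitem{Ca} A. P. Calder\'on, \emph{Commutators of singular integral operators}, Proc. Nat. Acad. Sci. U.S.A. \textbf{53} (1965), 1092--1099.

\bibitem{CFMS} \'A. Castro, D. Faraco, F. Mengual, M. Solera, \emph{A proof of Vishik's nonuniqueness theorem for the forced 2D Euler equation}, arXiv:2404.15995.

\bibitem{Chae} D. Chae, \emph{Global regularity for the 2D Boussinesq equations with partial viscosity terms}, Adv. Math. \textbf{203} (2006), 497--513.

\bibitem{Ch} H. Choi, \emph{Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity}, arXiv:2610.37653.

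\bibitem{Co} M. P. Coiculescu, \emph{Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II}, arXiv:2610.30655 and arXiv:2611.10211.

\bibitem{DP} R. Danchin, M. Paicu, \emph{Global well-posedness issues for the inviscid Boussinesq system with Yudovich's type data}, Comm. Math. Phys. \textbf{290} (2009), 1--14.

\bibitem{DL} R. J. DiPerna, P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. \textbf{98} (1989), 511--547.

\bibitem{EN} K.-J. Engel, R. Nagel, \emph{One-Parameter Semigroups for Linear Evolution Equations}, Springer, 2000.

\bibitem{Fl} G. R. Flierl, \emph{On the instability of geostrophic vortices}, J. Fluid Mech. \textbf{197} (1988), 349--388.

\bibitem{HKR} T. Hmidi, S. Keraani, F. Rousset, \emph{Global well-posedness for Euler-Boussinesq system with critical dissipation}, Comm. Partial Differential Equations \textbf{36} (2011), 420--445.

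\bibitem{HZ} T. Hmidi, M. Zerguine, \emph{On the global well-posedness of the Euler-Boussinesq system with fractional dissipation}, Phys. D \textbf{239} (2010), 1387--1401.

\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song, W. Zhang, \emph{Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity}, arXiv:2610.40553.

\bibitem{LWXY} Q. Li, J. Wu, X. Xu, Z. Ye, \emph{Global regularity of the two-dimensional fractional Boussinesq equations with critical dissipation}, arXiv:2611.08765.

\bibitem{Lin} Z. Lin, \emph{Nonlinear instability of ideal plane flows}, Int. Math. Res. Not. (2004), no. 41, 2147--2178.

\bibitem{Lo} E. N. Lorenz, \emph{The predictability of a flow which possesses many scales of motion}, Tellus \textbf{21} (1969), 289--307.

\bibitem{Vi} M. Vishik, \emph{Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II}, arXiv:1805.09426 and arXiv:1805.09440.

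\bibitem{WZ} H. Wang, Z. Zhang, \emph{A frequency localized maximum principle applied to the 2D quasi-geostrophic equation}, Comm. Math. Phys. \textbf{301} (2011), 105--129.

\bibitem{WX} G. Wu, L. Xue, \emph{Global well-posedness for the 2D inviscid B\'enard system with fractional diffusivity and Yudovich's type data}, J. Differential Equations \textbf{253} (2012), 100--125.

\bibitem{XX} X. Xu, L. Xue, \emph{Yudovich type solution for the 2D inviscid Boussinesq system with critical and supercritical dissipation}, J. Differential Equations \textbf{256} (2014), 3179--3207.

\bibitem{Ye} Z. Ye, \emph{Global well-posedness for the 2D Euler-Boussinesq-B\'enard equations with critical dissipation}, arXiv:2306.10670.

\bibitem{Yu} V. Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. \textbf{3} (1963), 1032--1066.

\end{thebibliography}
\end{document}
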